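\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sm}{\setminus}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\best}{\operatorname{best}}
\newcommand{\proc}[1]{\text{\normalfont\textsc{#1}}}
\newcommand{\Improve}{\proc{Improve}}
\newcommand{\Merge}{\proc{Merge}}
\newcommand{\Main}{\proc{Main}}
\newcommand{\Solve}{\proc{Solve}}
\newcommand{\Step}{\proc{Step}}
\newcommand{\Remove}{\proc{Remove}}
\newcommand{\RBR}{\emph{Random-Block-Removal}}

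\title{An $\exp(\tilde O(n^{1/3}))$ algorithm for Acyclic Unique Sink Orientations\\ and LP-type problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
\noindent
We show that the sink of an Acyclic Unique Sink Orientation (AUSO) of a binary or non-binary hypercube, with $n$ states and $m$ actions, can be found using an expected number of $\exp(O(n^{1/3}\log^{10}n))\cdot\log m$ vertex queries. The Random-Facet algorithm of Kalai and of Matou\v{s}ek, Sharir and Welzl (1992) has $\sqrt n$ in the exponent, and so do its refinements, including the recent ones of Zwick and of Hansen and Zwick. We replace this square root by a cube root.

The same algorithm solves every LP-type problem with $m$ constraints and combinatorial dimension $d$ using an expected number of $O(dm\log m)+\exp(O(d^{1/3}\log^{10}d))\cdot\log m$ violation tests, basis computations and comparisons of bases.

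The algorithm removes many random actions at a time. It then examines all small subsets of the removed actions that might have to be put back. Most of these subsets can be examined at an exponentially reduced cost. The analysis replaces the number of frozen states by a potential that measures how well the remaining solutions survive random removals.
\end{abstract}

\section{Introduction}

In 1992, Kalai~\cite{Kal92} and Matou\v{s}ek, Sharir and Welzl~\cite{MSW96} found randomized simplex algorithms with a subexponential number of pivoting steps. These algorithms, now known as \emph{Random-Facet}, use almost no geometry. They extend to LP-type problems~\cite{MSW96}, to G\"artner's abstract optimization problems~\cite{Gar95}, and to Acyclic Unique Sink Orientations (AUSOs) of hypercubes~\cite{SW01,Gar02}. Through these abstractions they also solve 2-player turn-based stochastic games~\cite{Lud95,BV05,Hal07}.

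Later work sharpened the bounds without changing their shape. G\"artner~\cite{Gar02} proved a bound of $e^{2\sqrt n}$ for binary AUSOs of dimension $n$. Hansen and Zwick~\cite{HZ26} recently reduced it to $e^{\sqrt{(2+o(1))n}}$. For non-binary AUSOs with $n$ states and $m$ actions, a bound of $e^{O(\sqrt{n\ln(m/n)})}$ follows from Hansen and Zwick~\cite{HZ15}. Zwick~\cite{Zwi26} showed that it holds already for the plain \emph{Random-Action-Removal} algorithm, and asked for faster algorithms. For LP-type problems of dimension $d$, the standard combination of Random-Facet with Clarkson's algorithms~\cite{Cla95} has the term $e^{O(\sqrt{d\log d})}$ in its running time~\cite{GW96}. In the other direction, Balig\'acs, Disser and Mosis~\cite{BDM26} proved that every randomized algorithm needs $n^{\Omega(\log n)}$ queries on some AUSO, and left open the gap between this and $e^{O(\sqrt n)}$.

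We show that the square root is not the right answer. Write $n$ and $d$ for integers that are at least $2$.

\begin{theorem}\label{T:auso}
There is a randomized algorithm that finds the sink of any AUSO with $n$ states and $m$ actions using an expected number of $\exp(O(n^{1/3}\log^{10}n))\cdot\log m$ vertex queries. Its expected running time is $\exp(O(n^{1/3}\log^{10}n))\cdot m^{O(1)}$.
\end{theorem}

\begin{theorem}\label{T:lp}
There is a randomized algorithm that solves any LP-type problem with $m$ constraints and combinatorial dimension at most $d$ using an expected number of $O(dm\log m)+\exp(O(d^{1/3}\log^{10}d))\cdot\log m$ violation tests, basis computations and comparisons of the values of two bases.
\end{theorem}

The algorithm of Theorem~\ref{T:auso} sees only the directions of edges. By the reduction described in~\cite[Section~3]{Zwi26}, it solves a non-degenerate turn-based stochastic game, in which one player has $n$ states and $m$ actions, by evaluating $\exp(\tilde O(n^{1/3}))\cdot m\log m$ strategies in expectation. This count does not depend on the rewards or the probabilities. (In terms of the bit length of the input, a quasipolynomial algorithm for turn-based stochastic mean-payoff games was recently announced~\cite{Ope26}. It works on the numerical data of the game and does not apply to AUSOs.)

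Here is an outline of the algorithm, which we call \RBR. Take $m=2n$, ignore logarithmic factors, and divide the way to the sink into $L$ units of progress. We can afford quasipolynomially many recursive calls per unit. Removing a random set $X$ of about $n/L$ actions gives a subproblem that is one unit easier. The optimum of this subproblem may be poor. However, a vertex that is good enough to advance the original problem by one unit can be found by putting back only $j\approx |X|/L$ of the removed actions. We do not know which, so every subset of $X$ of size at most $j$ is a \emph{candidate}.

There are far too many candidates to treat each by an ordinary recursive call. Instead, we put back a \emph{pool} of about $j$ random candidates together, and solve the resulting subproblem. By symmetry, a further random candidate is unlikely to disturb the most significant part of the solution. More precisely, its actions can be ordered so that putting back the $y$-th one is about $y$ units easier. This pays for trying all choices of the first $y$ actions. Half of the candidates are disposed of in this way, and we repeat with the rest. The pool must be much smaller than $X$. This is the condition $(n/L^2)^2\ll n/L$, or $L\gg n^{1/3}$.

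The main difficulty is to define progress so that this outline is correct on every instance. The classical measure is the number of frozen states. It is not enough here, because the remaining good vertices may all need many actions of $X$ without any single action being needed by all of them. We therefore add a potential that measures the probability that some good vertex survives a random removal, optimized over the rates at which the actions are removed.

Several ingredients are borrowed. Frozen states come from the analyses of Random-Facet~\cite{MSW96,Gar02,Zwi26}. Running a solver until it shows that many elements can be removed is an idea of Kalai~\cite{Kal92} and G\"artner~\cite{Gar95}, developed further in~\cite{HZ15,HZ26}. The symmetry argument for pools is a variant of the sampling lemma~\cite{Cla95,GW01}. The count at the end of Lemma~\ref{L:few} is in the style of Clarkson and Shor~\cite{CS89} and of the fragment arguments in~\cite{ALWZ21,FKNP21,PP24}. Lemma~\ref{L:containers} uses the method of fingerprints and containers~\cite{KW82,BMS15,ST15}; Campos and Samotij~\cite{CS24} also build containers from conditional probabilities of a random set.

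\subsection*{Paper organization}

Section~\ref{S:auso} defines the problems and reduces Theorems~\ref{T:auso} and~\ref{T:lp} to one abstract statement, Theorem~\ref{T:abstract}. Section~\ref{S:alg} describes the algorithm. Section~\ref{S:potential} introduces the potential, and Section~\ref{S:few} shows how it limits the number of elements that must be put back. Section~\ref{S:analysis} proves that the algorithm succeeds with high probability, and Section~\ref{S:time} bounds its running time. Section~\ref{S:concl} lists open problems.

\section{AUSOs, LP-type problems and a common abstraction}\label{S:auso}

Let $A_1,\dots,A_n$ be disjoint finite sets, where $A_i$ is the set of \emph{actions} of \emph{state} $i$, and let $m=\sum_i|A_i|$. A \emph{vertex} is a set that contains exactly one action of each state. Two vertices are adjacent if they differ in one state. Restricting each $A_i$ to a nonempty subset gives a \emph{subcube}. An \emph{AUSO} is an acyclic orientation of this graph in which every subcube has exactly one sink. It is \emph{binary} if $|A_i|=2$ for all $i$. A \emph{vertex query} reveals the directions of the edges at one vertex. In the analysis we fix an injective real function $f$ on the vertices that increases along every edge. The sink of a subcube is then the maximizer of $f$ on it.

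An \emph{LP-type problem} is a finite set $H$ of constraints with a function $w$ from $2^H$ to a totally ordered set, satisfying two conditions for all $F\subseteq G\subseteq H$. First, $w(F)\le w(G)$. Second, if $w(F)=w(G)<w(G\cup\{h\})$, then $w(F)<w(F\cup\{h\})$. A \emph{basis} is a set all of whose proper subsets have smaller value, and the \emph{combinatorial dimension} is the largest size of a basis. For a basis $B$ and a constraint $h$, a \emph{violation test} decides whether $w(B\cup\{h\})>w(B)$. A \emph{basis computation} returns a basis $B'\subseteq B\cup\{h\}$ with $w(B')=w(B\cup\{h\})$. The task is to find a basis of value $w(H)$.

We work with the following variant of the abstract optimization problems of G\"artner~\cite{Gar95}.

\begin{definition}\label{D:abstract}
An \emph{abstract problem} of size $m$ and dimension $d$, where $1\le d\le m$, consists of a set $H$ of $m$ \emph{elements}, a family $\cB$ of subsets of $H$ of size at most $d$, called \emph{bases}, and a function $f:\cB\to\mathbb R$. A basis is \emph{optimal in} $G\subseteq H$ if it maximizes $f$ among the bases contained in $G$. The algorithm is given $H$, $d$, one basis, and two oracles.
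\begin{itemize}
\item $\Improve(G,B)$, for a basis $B\subseteq G$, returns a basis $B'\subseteq G$ with $f(B')>f(B)$, or reports that $B$ is optimal in $G$.
\item $\Merge(B_1,B_2,B_3)$ chooses two of the three given bases. It replaces them by one basis that is contained in their union and whose value is at least the value of each of them.
\end{itemize}
\end{definition}

If values can be compared, then $\Merge$ simply keeps the better of two bases. The weaker form above lets us avoid comparisons in an AUSO.

\begin{theorem}\label{T:abstract}
In any abstract problem, a basis that is optimal in $H$ can be found using an expected number of $\exp(O(d^{1/3}\log^{10}m))$ oracle calls and other operations.
\end{theorem}

To deduce the main theorems we use Clarkson's iterated reweighting algorithm~\cite{Cla95}, in its abstract form~\cite{GW96,GMRS08}. It solves an LP-type problem with $m$ constraints and dimension at most $d$ in an expected number of $O(d\log m)$ rounds. Each round chooses a set of at most $6d^2$ constraints and needs only the list of the constraints that violate the optimum of this set.

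\begin{proof}[Proof of Theorem~\ref{T:lp}]
The bases contained in a set of at most $6d^2$ constraints form an abstract problem, with $f$ given by the order of their values and with $\emptyset$ as the initial basis. To implement $\Improve(G,B)$, look for a constraint of $G$ that violates $B$ and perform a basis computation. If there is none, the second axiom gives $w(B)=w(G)$. One comparison implements $\Merge$. By Theorem~\ref{T:abstract}, a round of Clarkson's algorithm thus costs $\exp(O(d^{1/3}\log^{10}d))$ operations in expectation, plus $m$ violation tests.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:auso}]
An AUSO is an abstract problem with $d=n$, whose elements are the actions and whose bases are the vertices. One query implements $\Improve$. The actions of two vertices span a binary subcube, whose dimension is the number of states in which they differ. The sink of this subcube is a valid result of merging them.

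Consider binary AUSOs first. Given three vertices, in each state some two of them agree. Hence some two of them differ in at most $2n/3$ states, and we can merge these two recursively. If $T(n)$ is the worst expected cost on binary AUSOs of dimension at most $n$, then Theorem~\ref{T:abstract} gives
\[ T(n)\;\le\;\exp(O(n^{1/3}\log^{10}n))\cdot\bigl(1+T(\lfloor 2n/3\rfloor)\bigr)\,. \]
The exponents decrease geometrically, so $T(n)=\exp(O(n^{1/3}\log^{10}n))$.

In a general AUSO, we merge any two vertices using the binary algorithm. This gives the bound $\exp(O(n^{1/3}\log^{10}m))$. Finally, fix a vertex $a$, and for a set $G$ of actions let $w(G)$ be the value of the sink $s$ of the subcube with actions $G\cup a$. This is an LP-type problem of dimension at most $n$. The actions that violate $G$ correspond to the outgoing edges of $s$. A round of Clarkson's algorithm therefore amounts to finding and querying the sink of a subcube with at most $6n^2+n$ actions.
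\end{proof}

The rest of the paper proves Theorem~\ref{T:abstract}. We assume that $m$ exceeds a sufficiently large absolute constant, since otherwise repeated calls to $\Improve$ suffice.

\section{The \RBR\ algorithm}\label{S:alg}

Throughout, let
\[ \ell=\lceil\log_2m\rceil\qquad\text{and}\qquad L=\lceil d^{1/3}\ell^5\rceil\,. \]
The top procedure is $\Main(N,G,B)$. Here $G\subseteq H$ is the set in which we optimize, $B\subseteq G$ is a starting basis, and $N\subseteq G$ is the set of elements that the procedure may remove. The algorithm repeats $\Main(H,H,B)$ until it obtains an optimal basis.

If $|N|\le L$, then $\Main$ applies $\Improve$ in $G$ repeatedly, starting from $B$, at most $2^L+1$ times. Otherwise it calls $\Solve_0(\emptyset,B)$, which is described below.

\subsection{Parameters and conventions}

The procedures $\Solve$, $\Step$ and $\Remove$ share the sets $N$ and $G$ of the enclosing call of $\Main$, and the parameters
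\[ k=|N|\,,\qquad \Delta=\Bigl\lceil\frac{\min(d,k)}{L}\Bigr\rceil\,,\qquad p_i=\frac{2^i}{\Delta}\,,\qquad \nu_i=\frac{p_i}{100\ell}\qquad(i\ge0)\,. \]
Let $I$ be the least $i\ge0$ with $\nu_i\ge16/L$.

\begin{lemma}\label{L:param}
If $k>L$, then $\Delta\le2k/L$, $I<\ell$ and $\nu_I\le1/2$. If also $I\ge1$, then $2^I\ell^4\le L$ and $2^I\Delta\le k/\ell^{13}$.
\end{lemma}

\begin{proof}
The first bound and the case $I=0$ are clear. If $I\ge1$, then $\nu_I<32/L$, so $2\le2^I<3200\ell\Delta/L$. In particular $\Delta>1$, and hence $\Delta\le2\min(d,k)/L$. Since $d\le L^3/\ell^{15}$, we get $2^I\le6400\ell d/L^2\le6400L/\ell^{14}$ and $2^I\Delta\le12800k/\ell^{14}$. The claims follow, as $\ell$ is large and $L<m$.
\end{proof}

The argument of each of the three procedures is a \emph{position} $(R,B)$, where $R\subseteq N$ is the set of removed elements and $B\subseteq G\sm R$ is the starting basis. A call \emph{succeeds} if it returns a basis that $\Improve$ has reported to be optimal in $G\sm R$. A call \emph{finds} a basis $B'$ if an oracle returns $B'$ during the call, at any depth of the recursion, and $f(B')>f(B)$. Every basis found is contained in $G\sm R$. We use both terms for $\Main$ too, with $R=\emptyset$. Every basis that a call handles has value at least $f(B)$, so a basis found by a subcall is also found by its caller.

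The algorithm needs to recognize the bases that a call finds. If $\Merge$ is implemented by comparisons, or by solving a subcube, then every new basis is first returned by $\Improve$ and is strictly better than $B$. In general, $\Merge$ could return a new basis of value exactly $f(B)$. To cover all cases, we agree that only bases returned by $\Improve$ count as found. The condition $f(B')>f(B)$ then holds automatically.

\subsection{The procedures \texorpdfstring{$\Solve$ and $\Step$}{Solve and Step}}

The index $D$ of $\Solve_D$ is the amount of progress that is assumed to have been made already, so a larger $D$ means a cheaper call. If $D>3L\ell^2$, then $\Solve_D(R,B)$ makes the single call $\Improve(G\sm R,B)$. Otherwise it runs $\Step_D(R,B)$ independently $m^2$ times, and succeeds if one of these runs does.

The procedure $\Step_D$ maintains a set $U\subseteq N$ from which random elements are drawn. It uses procedures $\Remove_0,\dots,\Remove_I$, which have access to $U$ and $D$. A call $\Remove_i(R,B)$ has three possible outcomes. It may succeed. It may \emph{fail}, in which case the whole run of $\Step_D$ stops without success. Or it may return an \emph{obstacle}: a pair $(X,B')$ with $X\subseteq U$, such that $\Solve_{D+1}(R\cup X,B')$ has been called and did not succeed.

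\medskip\noindent\textbf{Procedure $\Step_D(R_0,B_0)$.}
\begin{enumerate}
\item Set $U=\emptyset$. While $|U|<k/2$, call $\Main(U,G\sm R_0,B_0)$. If the call succeeds, then succeed. Otherwise, if a basis that it found omits an element of $N\sm(R_0\cup U)$, add one such element to $U$. If there is no such element, stop without success.
\item For $i=0,1,\dots,I$, perform the following \emph{stage} $i$. Call $\Remove_i(R_0,B_0)$ independently $k$ times. If one of the calls succeeds, then succeed. Otherwise, let $X_1,\dots,X_k$ be the sets in the returned obstacles. Keep in $U$ only the elements that belong to at least $k\nu_i/4$ of these sets.
\item Stop without success.
\end{enumerate}

The obstacles roughly double in size from one stage to the next. We will see that an obstacle of stage $I$ would be too large to exist. The purpose of pruning $U$ is to drop the elements that the remaining good bases can hardly do without.

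\subsection{Removing one block}

\noindent\textbf{Procedure $\Remove_0(R,B)$.} Make up to $m$ independent attempts, and fail if all of them are abandoned. In an attempt, give each element of $U$ an independent exponential clock of rate $1$. Let $h_1,\dots,h_s$ be the elements whose clocks ring by time $\nu_0$, in the order in which they ring. We call $\{h_1,\dots,h_s\}$ a \emph{block}. Put $R^t=R\cup\{h_1,\dots,h_t\}$ and $B^0=B$. For $t=0,1,\dots$, call $\Solve_{D+1}(R^t,B^t)$ independently $k+1$ times, and apply the first of the following cases that holds.
\begin{enumerate}
\item One of the calls succeeded. Call $\Solve_{D+1}$ with the removed sets $R^{t-1},R^{t-2},\dots,R^0$ in turn, each time starting from the optimal basis just obtained. If all these calls succeed, then succeed. Otherwise abandon the attempt.
\item We have $t=s$. Return the obstacle $(\{h_1,\dots,h_s\},B^s)$.
\item One of the calls found a basis that omits $h_{t+1}$. Let $B^{t+1}$ be such a basis and continue.
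\item Otherwise, abandon the attempt.
\end{enumerate}

\subsection{Doubling the number of blocks}

\noindent\textbf{Procedure $\Remove_{i+1}(R,B)$,} for $0\le i<I$. Let $j=2^i\ell^4$, and let $Y$ be the least power of two with $Y\ge j$.
\begin{enumerate}
\item Call $\Remove_i(R,B)$. If it succeeds, then succeed. Otherwise let $(X,B')$ be the obstacle. For $A\subseteq X$, write
\[ R[A]=R\cup(X\sm A) \]
for the removed set after $A$ is put back. Let $\cE$ be the set of \emph{candidates}, initially all subsets of $X$ of size at most $j$.
\item Perform the following \emph{round} until $\cE$ is empty. Fail if it is not empty after $2m$ rounds.
\begin{enumerate}
\item Let the \emph{pool} $P$ be the union of $8\ell j$ independent uniformly random members of $\cE$.
\item Call $\Remove_i(R[P],B')$. If it returns an obstacle $(X',B'')$, return the obstacle $((X\sm P)\cup X',B'')$. Otherwise let $B_P$ be the optimal basis that it returns.
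\item Consider every chain $E_1\subseteq E_2\subseteq E_4\subseteq\dots\subseteq E_Y\subseteq X$ with $|E_y|\le y$ for all $y$. For $y=1,2,4,\dots,Y$, call $\Solve_{D+y}$ with the removed set $R[P\cup E_y]$. The first call starts from $B_P$, and each later call starts from the basis returned by the previous one. Leave the chain as soon as a call does not succeed. Chains that agree on $E_1,\dots,E_y$ share the calls made for these sets.
\item For every $E\in\cE$ that is the last set of a chain all of whose calls succeeded, \emph{record} the basis returned by the last call and delete $E$ from $\cE$.
\end{enumerate}
\item Apply $\Merge$ to the recorded bases until at most two remain. Call $\Solve_{D+1}$ with the removed set $R$ from each of them. Succeed if one of these calls succeeds, and fail otherwise.
\end{enumerate}

By Lemma~\ref{L:param} we have $Y\le L<m$, so $y$ takes at most $\ell$ values.

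The next lemma is all that we will know about the distribution of an obstacle. The \emph{blocks of} a call of $\Remove_i$ are those drawn by its subcalls of $\Remove_0$, not counting blocks drawn inside calls of $\Solve$. Put $M=2^{2\ell^2}$.

\begin{lemma}\label{L:blocks}
A call of $\Remove_i$ has at most $M$ blocks. If it returns an obstacle $(X,B')$, then $X\subseteq W$, where $W$ is the union of $2^i$ of its blocks and $|W\sm X|\le4^{i+1}\ell^9$. If $i=0$, then $X=W$.
\end{lemma}

\begin{proof}
The number of blocks is at most $m(2m+1)^i\le m^{2\ell}\le M$. The case $i=0$ is immediate. An obstacle of $\Remove_{i+1}$ is obtained from the obstacles of two different calls of $\Remove_i$, losing at most the elements of one pool. A pool has at most $8\ell j^2=8\cdot4^i\ell^9$ elements, and $2\cdot4^{i+1}\ell^9+8\cdot4^i\ell^9=4^{i+2}\ell^9$.
\end{proof}

\section{A potential for families of bases}\label{S:potential}

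Fix $N$, with $k=|N|>L$. For $z\in[0,\infty)^N$, a \emph{$z$-random set} contains each $h\in N$ independently with probability $1-e^{-z_h}$. The union of a $z$-random set and an independent $z'$-random set is $(z+z')$-random. A \emph{$\nu$-random subset of $U$} is a $\nu\one_U$-random set. Thus the union of $2^i$ independent blocks is a $\nu_i$-random subset of $U$.

For a family $\cS$ of bases and a set $X\subseteq N$, let $\cS_X=\{B\in\cS: B\cap X=\emptyset\}$, and write $\cS_h$ for $\cS_{\{h\}}$. For a $z$-random set $W$, define
\[ \pi(\cS,z)=\Pr[\cS_W\ne\emptyset]\qquad\text{and}\qquad\varphi(\cS,z)=-\ln\pi(\cS,z)\,. \]
If $\cS\ne\emptyset$, then $\varphi(\cS,z)$ is finite and smooth in $z$. It can only increase when $z$ grows or $\cS$ shrinks. A basis that avoids the union of two sets avoids each of them, so
\begin{equation}\label{E:super}
\varphi(\cS,z+z')\;\ge\;\varphi(\cS,z)+\varphi(\cS,z')\,.
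\end{equation}
Conditioning on whether $h\in W$ gives
\begin{equation}\label{E:russo}
-\frac{\partial\pi(\cS,z)}{\partial z_h}\;=\;\pi(\cS,z)-\pi(\cS_h,z)\,.
\end{equation}
For $\cS\neq\emptyset$ we thus have $\partial\varphi(\cS,z)/\partial z_h=1-\pi(\cS_h,z)/\pi(\cS,z)\in[0,1]$. As $-\ln x\ge1-x$, it follows that
\begin{equation}\label{E:gain}
\varphi(\cS_h,z)\;\ge\;\varphi(\cS,z)+\frac{\partial\varphi(\cS,z)}{\partial z_h}\,.
\end{equation}

\begin{definition}[Potential]
For a nonempty family $\cS$ of bases and a scale $p>0$, let
\[ \Phi_p(\cS)\;=\;\max_{t\in[0,\infty)^N}\ \Bigl(\frac{\varphi(\cS,pt)}{p}-\sum_{h\in N}\frac{e^{t_h}-1}{k}\Bigr)\,. \]
Fix a maximizer $t$. The \emph{weights} of $\cS$ at scale $p$ are the numbers $q_h=e^{t_h}/k$. We write $q(U)=\sum_{h\in U}q_h$.
\end{definition}

For any $B\in\cS$ we have $\varphi(\cS,pt)/p\le\sum_{h\in B\cap N}t_h$, so the maximum is attained. Since $x-(e^x-1)/k\le\ln k$ for $x\ge0$, we also get
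\begin{equation}\label{E:range}
0\;\le\;\Phi_p(\cS)\;\le\;\min(d,k)\,\ell\,.
\end{equation}
The potential can only increase when $\cS$ shrinks. All weights are at most $1$, because if $q_h>1$, then $t_h>0$ and the derivative of the maximized expression in $t_h$ is negative.

The next two lemmas are complementary. The first says that a set of small weight can be sampled safely, in every subfamily whose potential is not much larger.

\begin{lemma}\label{L:safe}
Let $q$ be the weights of $\cS$ at scale $p$. For every nonempty $\cT\subseteq\cS$ and every $U\subseteq N$,
\[ \varphi(\cT,p\one_U)\;\le\;p\,\bigl(\Phi_p(\cT)-\Phi_p(\cS)+2q(U)\bigr)\,. \]
\end{lemma}

\begin{proof}
Let $t$ be the maximizer for $\cS$, and use $t+\one_U$ in the definition of $\Phi_p(\cT)$. By~\eqref{E:super}, $\varphi(\cT,pt+p\one_U)\ge\varphi(\cS,pt)+\varphi(\cT,p\one_U)$. The subtracted sum grows by $(e-1)q(U)\le2q(U)$.
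\end{proof}

The second says that a removal that does not raise the potential much is confined, in each weight class, to one of a few small sets.

\begin{lemma}\label{L:containers}
Let $q$ be the weights of $\cS$ at scale $p$, let $\eta\ge4/k$, and let $C=\{h:\eta\le q_h<2\eta\}$. Call $X\subseteq N$ \emph{harmless} if $\cS_X\ne\emptyset$ and $\Phi_p(\cS_X)\le\Phi_p(\cS)+\Delta$. There are at most $(k+1)^{4p\Delta/\eta}$ sets, called \emph{containers}, each of size at most $4\Delta/\eta$, such that for every harmless $X$ the set $X\cap C$ lies in a container.
\end{lemma}

\begin{proof}
Let $t$ be the maximizer for $\cS$. Note that $t_h\ge\ln4>1$ for $h\in C$. For a harmless set $S$, define
\[ V(S)\;=\;\max_{a\in[0,1]^C}\ \Bigl(\frac{\varphi(\cS_S,p(t-a))-\varphi(\cS,pt)}{p}+\frac\eta4\|a\|_1\Bigr)\,, \]
where $a$ is extended by zeros outside $C$. Taking $a=0$ shows that $V(S)\ge0$. Fix a maximizer $a=a(S)$, and let $K(S)=\{h\in C:a_h=1\}$.

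Passing from $t$ to $t-a$ decreases the sum in the definition of $\Phi_p$ by $\sum_hq_h(1-e^{-a_h})\ge\frac\eta2\|a\|_1$. Therefore
\[ \Delta\;\ge\;\Phi_p(\cS_S)-\Phi_p(\cS)\;\ge\;V(S)+\frac\eta4\|a\|_1\,. \]
Hence $V(S)\le\Delta$ and $|K(S)|\le4\Delta/\eta$.

If $h\in C\sm K(S)$, then $a_h$ can be increased, and this does not help. So $\partial\varphi(\cS_S,z)/\partial z_h\ge\eta/4$ at $z=p(t-a)$. If $S\cup\{h\}$ is harmless, then~\eqref{E:gain}, with the same $a$, gives $V(S\cup\{h\})\ge V(S)+\eta/(4p)$.

Now let $X$ be harmless. All its subsets are harmless too. Start with $S=\emptyset$, and as long as $X\cap C$ has an element outside $K(S)$, add such an element to $S$. Since $0\le V\le\Delta$, this stops after at most $4p\Delta/\eta$ steps, with $X\cap C\subseteq K(S)$. The containers are the sets $K(S)$ for harmless $S$ of size at most $4p\Delta/\eta$.
\end{proof}

\section{Bases that use few elements of a random set}\label{S:few}

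Lemma~\ref{L:safe} gives only an exponentially small probability that a family survives a random removal. We now show that this is enough to find, with high probability, a basis that uses \emph{few} elements of a somewhat sparser random set $W$. The algorithm chooses its pools and starting bases after it has seen $W$. So the statement must hold simultaneously for all subsets of $W$ and all thresholds. Write $\cS_X^{>\lambda}=\{B\in\cS_X:f(B)>\lambda\}$.

\begin{lemma}\label{L:few}
Let $\cS$ be a family of bases, $U\subseteq N$, $0<\nu\le1/2$, $p=100\ell\nu$, and let $c\ge1$ be an integer. Let $W$ be a $\nu$-random subset of $U$. With probability at least $1-2^{-c}$, the following holds for every $X\subseteq W$ and every $\lambda$:
\[ \text{if }\ \varphi(\cS_X^{>\lambda},p\one_U)\le c\ell\,,\ \text{ then some }B\in\cS_X^{>\lambda}\text{ has }|B\cap W|\le c\,. \]
\end{lemma}

\begin{proof}
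It suffices to consider the finitely many thresholds that are values of bases or are equal to $-\infty$. Let $\gamma=c/(32\nu)$. For a family $\cT$, define
\[ Z(\cT)\;=\;1+\gamma\int_0^pe^{\gamma s}\,\pi(\cT,s\one_U)\,ds\,. \]
Thus $Z(\cT)>1$ if and only if $\cT\ne\emptyset$. Write $g(s)=\pi(\cT,s\one_U)$. Since $g$ is non-increasing and at most $1$,
\begin{equation}\label{E:Zlarge}
Z(\cT)\;\ge\;1+g(p)(e^{\gamma p}-1)\;\ge\;g(p)\,e^{\gamma p}\,.
\end{equation}
By~\eqref{E:russo} and integration by parts,
\begin{equation}\label{E:Zsum}
\sum_{h\in U}\bigl(Z(\cT)-Z(\cT_h)\bigr)\;=\;-\gamma\int_0^pe^{\gamma s}g'(s)\,ds\;\le\;\gamma g(0)+\gamma\,(Z(\cT)-1)\;\le\;\gamma Z(\cT)\,.
\end{equation}

Let $\omega(\sigma)=1+\frac12+\dots+\frac1\sigma$, with $\omega(0)=0$. Note that $\omega(\sigma)\le\ell$ for $\sigma\le m$. For $A\subseteq U$ and an integer $\sigma>c$, let $\mu(A,\sigma)$ be the largest threshold $\mu$ with $\ln Z(\cS_A^{>\mu})>c\,\omega(\sigma)$. With $\cT=\cS_A^{>\mu(A,\sigma)}$, let
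\[ K(A,\sigma)\;=\;\Bigl\{h\in U\sm A:\ Z(\cT_h)\le\Bigl(1-\frac c{2\sigma}\Bigr)Z(\cT)\Bigr\}\,. \]
If there is no such threshold, let $K(A,\sigma)=\emptyset$. By~\eqref{E:Zsum}, $|K(A,\sigma)|\le2\gamma\sigma/c=\sigma/(16\nu)$.

Call $W$ \emph{exceptional} if it has a subset $\Sigma$ of size $\sigma>c$ with $\Sigma\subseteq K(W\sm\Sigma,\sigma)$. For disjoint $A,\Sigma\subseteq U$ we have $\Pr[W=A\cup\Sigma]=\Pr[W=A]\,(e^\nu-1)^{|\Sigma|}$, and $e^\nu-1\le2\nu$. So the probability that $W$ is exceptional is at most
\[ \sum_{\sigma>c}\ \sum_{A\subseteq U}\Pr[W=A]\binom{|K(A,\sigma)|}{\sigma}(2\nu)^\sigma\;\le\;\sum_{\sigma>c}\Bigl(\frac e8\Bigr)^\sigma\;\le\;2^{-c}\,. \]

Suppose that $W$ is not exceptional, and let $X$ and $\lambda$ satisfy the hypothesis. For $\Sigma\subseteq W\sm X$ and a threshold $\mu$, define the \emph{score} of $(\Sigma,\mu)$ to be
\[ \ln Z(\cS_{W\sm\Sigma}^{>\mu})-c\,\omega(|\Sigma|)\,. \]
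As $\gamma p>3c\ell$, the score of $(W\sm X,\lambda)$ is positive by~\eqref{E:Zlarge}. Let $\mu\ge\lambda$ be the largest threshold that occurs in a pair of positive score. Let $\Sigma\subseteq W\sm X$ maximize the score for this $\mu$. Put $\sigma=|\Sigma|$, $A=W\sm\Sigma$ and $\cT=\cS_A^{>\mu}$.

Assume that $\sigma>c$. By the choice of $\mu$ we have $\mu=\mu(A,\sigma)$. For $h\in\Sigma$, the score of $\Sigma\sm\{h\}$ is at most that of $\Sigma$, so
\[ Z(\cT_h)\;\le\;e^{-c/\sigma}Z(\cT)\;\le\;\Bigl(1-\frac c{2\sigma}\Bigr)Z(\cT)\,. \]
Thus $\Sigma\subseteq K(A,\sigma)$, and $W$ is exceptional, a contradiction. Hence $\sigma\le c$. Since the score is positive, $\cT$ is nonempty. Any $B\in\cT$ belongs to $\cS_X^{>\lambda}$ and satisfies $B\cap W\subseteq\Sigma$.
\end{proof}

\section{Analyzing the \RBR\ algorithm}\label{S:analysis}

\begin{definition}[Level]
Let $|N|>L$. The set of \emph{frozen} elements of a nonempty family $\cS$ is $\Fr(\cS)=N\cap\bigcap_{B\in\cS}B$. For $R\subseteq N$, let
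\[ \lev(R,\cS)\;=\;\frac{L\,|R|}{k}+\frac{|\Fr(\cS)|}{\Delta}+\sum_{i=0}^I\frac{\Phi_{p_i}(\cS)}{\Delta}\,, \]
and let $\lev(R,\emptyset)=\infty$.
\end{definition}

Each term can only increase when $R$ grows or $\cS$ shrinks. By~\eqref{E:range} and Lemma~\ref{L:param}, a finite level is at most $2L+L\ell^2\le3L\ell^2$.

We prove a statement about arbitrary subfamilies of $\cB$, which the algorithm does not know. For a family $\cF$ and a position $(R,B)$, let
\[ \cF(R,B)\;=\;\{B'\in\cF:\ B'\subseteq G\sm R,\ f(B')>f(B)\}\,. \]

\begin{theorem}\label{T:correct}
Let $N\subseteq G\subseteq H$, and let $\cF\subseteq\cB$ be any family all of whose members contain $G\sm N$.
\begin{enumerate}
\item[(a)] If $|N|>L$ and $\lev(R,\cF(R,B))\ge D$, then with probability at least $1-2^{-m^2}$ the call $\Solve_D(R,B)$ succeeds or finds a basis outside $\cF$.
\item[(b)] With probability at least $1-2^{-m^2}$, the call $\Main(N,G,B)$ succeeds or finds a basis that does not contain $G\sm N$.
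\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. It is by induction on $|N|$ and, for fixed $N$, by downward induction on $D$.

If $|N|\le L$, then at most $2^L$ bases lie between $G\sm N$ and $G$, and (b) is clear. If $|N|>L$, then (b) is the case $D=0$ of (a). If $D>3L\ell^2$, then $\cF(R,B)=\emptyset$, so the single call of $\Improve$ proves (a). It remains to show the following. If $D\le3L\ell^2$ and $\lev(R_0,\cF(R_0,B_0))\ge D$, then one run of $\Step_D(R_0,B_0)$ succeeds or finds a basis outside $\cF$ with probability at least $1/2$.

\subsection{The setting of one step}

Fix such a run, and let $\cS=\cF(R_0,B_0)$. Finding a basis outside $\cF$ is a good outcome, so we stop following the run when this happens. We also stop following it when a call of $\Solve$ or $\Main$ violates the induction hypothesis. The run makes $m^{O(\ell+L)}=2^{o(m^2)}$ such calls (see Section~\ref{S:time}). We apply the hypothesis to each of them with at most two families, both determined before the call. A violation therefore has probability $o(1)$. All statements below refer to the part of the run that we follow.

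By (b), each call of $\Main$ in the first part of $\Step_D$ succeeds or finds a basis that omits an element of $G\sm(R_0\cup U)$. Such a basis belongs to $\cS$, so the omitted element belongs to $N$. Hence, unless the run has already succeeded, it enters stage $0$ with
\begin{equation}\label{E:U}
\cS\ne\emptyset\,,\qquad|U|\ge k/2\,,\qquad U\cap\bigl(R_0\cup\Fr(\cS)\bigr)=\emptyset\,.
\end{equation}
Let $q^{(i)}$ be the weights of $\cS$ at scale $p_i$. Call a family $\cT\subseteq\cS$ \emph{$y$-close} if it is nonempty and
\[ |\Fr(\cT)|\le|\Fr(\cS)|+y\Delta\qquad\text{and}\qquad\Phi_{p_i}(\cT)\le\Phi_{p_i}(\cS)+y\Delta\quad\text{for }0\le i\le I\,. \]
Every position $(R,B)$ that occurs in the run has $R\supseteq R_0$ and $f(B)\ge f(B_0)$, so $\cF(R,B)=\cS_R^{>f(B)}$. The monotonicity of the terms of the level and the induction hypothesis give:
\begin{enumerate}
\item[(P1)] If $\cF(R,B)$ is not $y$-close, where $y\ge1$, then $\Solve_{D+y}(R,B)$ succeeds.
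\item[(P2)] If $|R|\ge|R_0|+k/L$, then $\Solve_{D+1}(R,B)$ succeeds.
\end{enumerate}

When we analyze a call of $\Remove_i$, we imagine that the clocks of $M$ blocks are drawn at its start and used in order. By Lemma~\ref{L:blocks}, the set $W$ that covers its obstacle is one of at most $M^{2^i}$ \emph{possible unions}. Each possible union, considered on its own, is a $\nu_i$-random subset of $U$.

\subsection{The procedures \texorpdfstring{$\Remove_i$}{Remove} rarely fail}

\begin{lemma}\label{L:base}
Given the history before it, a call of $\Remove_0$ fails with probability at most $2^{-m}$.
\end{lemma}

\begin{proof}
Consider an attempt, and an index $t$ at which none of the $k+1$ calls succeeded. The families $\cS_{R^t}^{>\lambda}$ form a chain as $\lambda$ varies. Let $\cT^t$ be the smallest of them that is $1$-close, if there is one. Call $h\in U$ \emph{bad at $t$} if it is frozen in $\cT^t$, or if no basis found by the $k+1$ calls omits it.

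By~\eqref{E:U}, a $1$-close family has at most $\Delta$ frozen elements in $U$. So at most $\Delta$ elements are bad for the first reason. For the second reason, let $F_r$ be the set of elements of $N$ that belong to all bases found by the first $r$ calls, with $F_0=N$. These sets decrease, so $F_r=F_{r-1}$ for some $r\le k+1$. The $r$-th call neither succeeded nor found a basis outside $\cF'=\{B\in\cF:B\supseteq F_{r-1}\}$. By the induction hypothesis for $\cF'$, the family $\cF'(R^t,B^t)\subseteq\cS$ has level less than $D+1$, and is therefore $1$-close. All of $F_{r-1}$ is frozen in it. Thus $|U\cap F_{k+1}|\le\Delta$, and at most $2\Delta$ elements are bad at $t$.

The set of elements that are bad at $t$ is determined without looking at the clocks after the $t$-th ring. As the clocks are memoryless, bad elements ring at a total rate of at most $2\Delta$. The probability that the attempt meets an element $h_{t+1}$ that is bad at $t$ is thus at most $2\Delta\nu_0\le1/2$.

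If it meets no such element, the attempt is not abandoned. Case 4 clearly does not occur. In case 1, consider the call with removed set $R^t$. It starts from a basis $B^*$ that is optimal in $G\sm R^{t+1}$. If $\cT^t$ exists, one of its members omits $h_{t+1}$, and so has value at most $f(B^*)$. Then $\cS_{R^t}^{>f(B^*)}$ is strictly smaller than $\cT^t$. Whether or not $\cT^t$ exists, $\cS_{R^t}^{>f(B^*)}$ is not $1$-close, and the call succeeds by (P1).
\end{proof}

\begin{lemma}\label{L:pool}
Let $0\le i<I$, and suppose that $q^{(i)}(U)\le3600\,\ell^4\Delta$. Given the history before it, a call of $\Remove_{i+1}$ fails, other than through the failure of a subcall, with probability at most $2^{-\ell^3}+2^{-m}$.
\end{lemma}

\begin{proof}
Use the notation of the procedure, and let $\cT=\cF(R,B)$. Throughout, $y$ ranges over $1,2,4,\dots,Y$. By Lemma~\ref{L:safe}, every $y$-close family $\cT'$ satisfies
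\[ \varphi(\cT',p_i\one_U)\;\le\;2^i\,(y+7200\,\ell^4)\;\le\;yj\ell\,. \]
Apply Lemma~\ref{L:few} to $\cT$, with $\nu=\nu_i$ and $c=yj$, for each $y$ and each possible union of the first call of $\Remove_i$. The total probability of an exception is at most $\ell M^{2^i}2^{-j}\le2^{-\ell^3}$. Outside this event the obstacle $(X,B')$ has the following property.
\begin{equation}\label{E:near}
\begin{gathered}
\text{For every $A\subseteq X$, $\lambda$ and $y$: if $\cT_{X\sm A}^{>\lambda}$ is $y$-close,}\\
\text{then it contains a basis with at most $yj$ elements in $X$.}
\end{gathered}
\end{equation}

We next show that each round deletes at least half of the candidates in expectation. For $A\subseteq X$, let $\best_y(A)$ be a basis of largest value among those $B''\in\cT$ with $B''\cap X\subseteq A$ and $|B''\cap X|\le yj$. Ties are broken by a fixed rule. For the pool $P$ and a candidate $E$, let
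\[ J_y\;=\;\best_y(P\cup E)\cap(E\sm P)\,, \]
with $J_y=\emptyset$ if there is no such basis. Call $E$ \emph{stable} if $|J_y|\le y/4$ for every $y$.

Let $E$ be a uniformly random member of $\cE$. It is exchangeable with the $8\ell j$ candidates that form $P$, and $\best_y(P\cup E)$ is a symmetric function of all these candidates. This basis has at most $yj$ elements in $X$. Each of them belongs exclusively to at most one of the $8\ell j+1$ candidates. Hence $\mathbb E|J_y|\le yj/(8\ell j+1)$, and by Markov's inequality $\Pr[|J_y|>y/4]\le1/(2\ell)$. Summing over $y$, we see that $E$ is stable with probability at least $1/2$.

We claim that a stable candidate $E$ is deleted, if the round reaches part (c). Let $E_Y=E$, and for $y<Y$ let
\[ E_y\;=\;J_1\cup J_2\cup J_4\cup\dots\cup J_{2y}\,. \]
Then $|E_y|\le y$ for every $y$, so this chain is examined. Put $E_{1/2}=J_1=\emptyset$. Suppose that the calls of the chain before index $y$ succeeded. The call of index $y$ then starts from a basis $B^*$ that is optimal in $G\sm R[P\cup E_{y/2}]$. Since $J_y\subseteq E_{y/2}$, the basis $\best_y(P\cup E)$, if it exists, lies in this set. Its value is therefore at most $f(B^*)$. It follows that
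\[ \cF(R[P\cup E_y],B^*)\;=\;\cT_{X\sm(P\cup E_y)}^{>f(B^*)} \]
contains no basis with at most $yj$ elements in $X$. By~\eqref{E:near} this family is not $y$-close, and the call succeeds by (P1). This proves the claim.

There are at most $2^m$ candidates. So the probability that $2m$ rounds are completed and leave a candidate is at most $2^m\cdot2^{-2m}=2^{-m}$.

Finally, suppose that $\cE$ becomes empty, and let $B^*$ be the best basis left after merging. It lies in $G\sm R$ and is at least as good as every recorded basis. Let $B''\in\cT$ have at most $j$ elements in $X$. Then $E=B''\cap X$ was a candidate. The basis recorded for $E$ is optimal in $G\sm R[P\cup E]$ for some pool $P$, and this set contains $B''$. So $f(B'')\le f(B^*)$. By~\eqref{E:near} with $A=X$ and $y=1$, the family $\cF(R,B^*)$ is not $1$-close. Thus $\Solve_{D+1}(R,B^*)$ succeeds by (P1).
\end{proof}

\subsection{Pruning leaves a large set of small weight}

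\begin{lemma}\label{L:prune}
Given the history before stage $i$, the following holds except with probability $O(1/m)+e^{-L}$. If the $k$ calls of the stage all return obstacles, then the new set $U'$ satisfies
\[ q^{(i)}(U')\le3600\,\ell^4\Delta\qquad\text{and}\qquad|U\sm U'|\le\frac k{4\ell}\,. \]
\end{lemma}

\begin{proof}
Write $q=q^{(i)}$. Apply Lemma~\ref{L:containers} to $\cS$ at scale $p_i$, for each $\eta\in\{4/k,8/k,16/k,\dots\}$ with $\eta\le1$. There are at most $\ell$ such values. Let $K$ be a container for $\eta$, and let $W$ be a possible union of one of the calls. Then $|W\cap K|$ is binomial with mean at most $4\nu_i\Delta/\eta\le2^i/\eta$. With $b=4\cdot2^i\ell^2/\eta$, the Chernoff bound gives $\Pr[|W\cap K|\ge b]\le2^{-b}$. For one call and one $\eta$, the number of pairs $(W,K)$ is at most
\[ M^{2^i}(k+1)^{4\cdot2^i/\eta}\;\le\;2^{3b/4}\,. \]
So, except with probability $k\ell\,2^{-\ell^2}=O(1/m)$, we have $|W\cap K|<b$ for all calls, all $\eta$ and all pairs.

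Let $(X_r,B')$ be one of the obstacles. By (P1), $\cF(R_0\cup X_r,B')$ is $1$-close. This family is contained in $\cS_{X_r}$, so $X_r$ is harmless. Its elements with weights in $[\eta,2\eta)$ therefore lie in a set $W\cap K$, and their total weight is at most $2\eta b=8\cdot2^i\ell^2$. The elements of weight less than $4/k$ have total weight at most $4$. Hence $q(X_r)\le9\cdot2^i\ell^3$. By the definition of $U'$,
\[ \frac{k\nu_i}4\,q(U')\;\le\;\sum_{r=1}^kq(X_r)\;\le\;9k\,2^i\ell^3\,. \]
Since $2^i/\nu_i=100\ell\Delta$, this is the first claim.

For the second claim, let $a=\lceil k/(4\ell)\rceil$. By Lemma~\ref{L:param},
\begin{equation}\label{E:mass}
\nu_ia\;\ge\;\frac{2^ik}{400\,\ell^2\Delta}\;\ge\;\frac{2^i\ell^3}{800}\,.
\end{equation}
Fix a set $A\subseteq U$ of size $a$, and one possible union $W_r$ for each of the $k$ calls. The sum $\sum_r|W_r\cap A|$ is binomial, with mean $ka(1-e^{-\nu_i})\ge\frac34k\nu_ia$. By the Chernoff bound it exceeds $\frac12k\nu_ia$, except with probability $e^{-k\nu_ia/24}$. There are at most $2^kM^{2^ik}\le2^{3\cdot2^ik\ell^2}$ choices of $A$ and of the unions. By~\eqref{E:mass}, the inequality holds for all choices, except with probability $e^{-k}\le e^{-L}$.

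Now let $W_r\supseteq X_r$ be the unions given by Lemma~\ref{L:blocks}. If $i=0$, then $W_r=X_r$. If $i\ge1$, then Lemma~\ref{L:param} and~\eqref{E:mass} give
\[ |W_r\sm X_r|\;\le\;4^{i+1}\ell^9\;\le\;\frac{4\cdot2^ik}{\ell^4\Delta}\;\le\;\frac{\nu_ia}4\,. \]
This is where we need $L$ to be of order $d^{1/3}$. It follows that $\sum_r|X_r\cap A|>\frac14k\nu_ia$, so some element of $A$ is kept. As this holds for every $A$, fewer than $a$ elements are dropped.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{T:correct}]
The run has at most $\ell$ stages and makes at most $2\ell kM=2^{O(\ell^2)}$ calls of the procedures $\Remove_i$. The exceptional events of Lemmas~\ref{L:base}, \ref{L:pool} and~\ref{L:prune}, and the violations of the induction hypothesis, thus have total probability $o(1)$. Suppose that none of them occurs, and that the run neither succeeds nor finds a basis outside $\cF$.

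Stage $i$ establishes the bound on $q^{(i)}(U)$ that Lemma~\ref{L:pool} requires for $\Remove_{i+1}$. The bound persists, since $U$ only shrinks. By induction on the stage, no call fails, and all $I+1\le\ell$ stages are completed. At the end, $|U|\ge k/2-\ell\cdot k/(4\ell)=k/4$. The obstacles of the last stage therefore satisfy
\[ \sum_{r=1}^k|X_r|\;\ge\;\frac{k\nu_I}4\cdot\frac k4\;\ge\;\frac{k^2}L\,. \]
So one of them has $|X_r|\ge k/L$. It is disjoint from $R_0$ by~\eqref{E:U}, and a call of $\Solve_{D+1}$ with the removed set $R_0\cup X_r$ did not succeed. This contradicts (P2).

One run of $\Step_D$ thus succeeds or finds a basis outside $\cF$ with probability at least $1/2$. The $m^2$ independent runs give (a).
\end{proof}

\section{Bounding the running time}\label{S:time}

\begin{proof}[Proof of Theorem~\ref{T:abstract}]
By Theorem~\ref{T:correct}(b) with $N=G=H$, a call $\Main(H,H,B)$ succeeds with probability at least $1-2^{-m^2}$. It is enough to bound its cost in the worst case.

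Consider a call of $\Main$ with $|N|>L$. A run of $\Step_D$ makes $m^{O(\ell)}$ calls of the procedures $\Remove_i$. A call of $\Remove_0$ makes $m^{O(1)}$ calls of $\Solve_{D+1}$. In a round of $\Remove_{i+1}$, the number of calls of $\Solve_{D+y}$ is at most the number of initial segments $E_1,\dots,E_y$ of chains, which is at most $(m+1)^{2y}$. Thus a call of $\Solve_D$ directly makes at most $m^{O(\ell+y)}$ calls of $\Solve_{D+y}$, for each $y\le L$, and no other calls of $\Solve$ with the same $N$.

Let $C(D)$ bound the total number of calls of $\Solve$ with this $N$ that one call of $\Solve_D$ generates, including itself. For some $\beta=m^{O(\ell)}$ with $\beta\geq 1$,
\[ C(D)\;\le\;1+\sum_{y=1}^L\beta^y\,C(D+y)\quad\text{for }D\le3L\ell^2\,,\qquad C(D)=1\quad\text{for }D>3L\ell^2\,. \]
Downward induction gives $C(D)\le(3\beta)^{3L\ell^2+L-D}$ for $D\le3L\ell^2+L$. Hence $C(0)=\exp(O(L\ell^4))$.

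Apart from its calls of $\Solve$, each such call makes at most $m^3$ calls of $\Main$, on sets of size less than $|N|/2$. Its other work, which includes listing the candidates and merging, is $\exp(O(L\ell))$. So the cost $T(k)$ of $\Main$ on sets $N$ of size at most $k$ satisfies
\[ T(k)\;\le\;\exp(O(L\ell^4))\cdot T(k/2)\quad\text{for }k>L\,,\qquad T(k)\le2^Lm^{O(1)}\quad\text{for }k\le L\,. \]
This recursion has depth at most $\ell$. Therefore $T(m)=\exp(O(L\ell^5))=\exp(O(d^{1/3}\log^{10}m))$.
\end{proof}

\section{Concluding remarks}\label{S:concl}

The randomized query complexity of finding the sink of a binary AUSO of dimension $n$ lies between $\exp(\Omega(\log^2n))$, by~\cite{BDM26}, and $\exp(\tilde O(n^{1/3}))$. We have not tried to optimize the power of the logarithm, and the improvement over Random-Facet is purely asymptotic. The exponent $1/3$ comes from the requirement that a pool be smaller than the removed set. We do not prove that it is optimal.

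Two features of the algorithm suggest further questions. It returns to bases that it has seen before, so it is not a pivoting rule. Can the same bound be achieved along a single improving path? Also, for LP-type problems we use comparisons of bases, which the hypercube structure let us avoid for AUSOs. Do violation tests and basis computations alone suffice for the bound of Theorem~\ref{T:lp}?

\end{document}
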